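\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\Hh}{\mathcal H}
\newcommand{\G}{\mathscr G}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
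\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Singularity of Gaussian measures for 2D Euler]{On the singularity of Gaussian measures under the 2D Euler flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the transport of Gaussian measures by the incompressible Euler flow on $\T^2$. For vorticities in $H^\sigma$, $\sigma>0$, with independent Fourier coefficients, we prove a dichotomy: either the measure is carried by shear flows or by cellular flows, or its image at every nonzero time is singular with respect to every Gaussian measure. This proves the quasi-invariance conjecture of Bedrossian and Latocca for all $\sigma>0$ and strengthens Liu's classification of invariant measures. Independence is not needed: the same singularity holds for every Gaussian measure with full support in a little H\"older space. At the endpoint $\sigma=0$ we classify the quasi-invariant measures with independent coefficients for arbitrary weak solutions, without assuming uniqueness.
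\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S1}

\subsection{Background and motivation}
When a PDE is started from Gaussian data, a basic question is whether the law of the solution keeps the null sets of the initial law. For many dispersive equations it does \cite{Tzv15,OST18}. We show that for two-dimensional ideal fluids with H\"older vorticity the opposite happens.

The equation is
\begin{equation}\label{euler}
\partial_t\Omega+U[\Omega]\cdot\nabla\Omega=0,\qquad U[\Omega]=\nabla^\perp\Delta^{-1}\Omega,
\end{equation}
for a real zero-mean vorticity on $\T^2=(\R/2\pi\Z)^2$, where $\nabla^\perp=(-\partial_2,\partial_1)$. The opposite sign convention for $U$ only reverses time. Write $e_n=e^{in\cdot x}$ and $\Z^2_*=\Z^2\setminus\{0\}$. The model random datum is
\begin{equation}\label{data}
\Omega_{in}=\sum_{n\in\Z^2_*}a_ng_ne_n .
\end{equation}
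Here $g_{-n}=\overline{g_n}$, and the real and imaginary parts of the $g_n$ in a half-lattice are independent $\mathcal N(0,1)$ variables. The sequence $a$ is real and even, and $a\in h^\sigma$ means $\sum|n|^{2\sigma}a_n^2<\infty$. Let $\mu_a$ be the law of \eqref{data}, and let $\mathcal S(a)=\{n:a_n\ne0\}$.

Bedrossian and Latocca \cite{BL26} proposed the following.

\begin{conjecture}
Let $\sigma>0$ and $a\in h^\sigma$. Then $\mu_a$ is quasi-invariant under \eqref{euler} if and only if $\mathcal S(a)$ lies on a line through the origin or on a circle centered at the origin.
\end{conjecture}

Liu \cite[Theorem~1]{Liu26} proved this with invariance in place of quasi-invariance. For quasi-invariance, \cite[Theorem~2]{Liu26} covers the case where $\mathcal S(a)$ lies on finitely many lines through the origin. That leaves out every measure with full Fourier support, for instance those with power-law spectra. We prove the conjecture in a stronger form, and we extend it to correlated coefficients and to $\sigma=0$.

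\subsection{Main results}
For $0<\alpha<1$, let $\X=c^\alpha_0(\T^2)$ be the closure in $C^\alpha$ of the smooth real zero-mean functions. Equation \eqref{euler} generates a group $(\Phi_t)_{t\in\R}$ of Borel bijections of $\X$. If $a\in h^\sigma$ and $\alpha<\sigma$, then $\mu_a$ is a Gaussian measure on $\X$. For these facts see \cite{Wol33,MB02,MY18} and \cite[Proposition~2.2]{Liu26}. Throughout, Gaussian measures may be degenerate and need not be centered.

\begin{definition}
A measure $\mu$ on $\X$ is \emph{invariant} if $(\Phi_t)_*\mu=\mu$ for all $t$, and \emph{quasi-invariant} if $(\Phi_t)_*\mu\sim\mu$ for all $t$. We write $\perp$ for mutual singularity.
\end{definition}

\begin{definition}
As in \cite{EHS17,Liu26}, a pair $p,q\in\Z^2_*$ is \emph{non-degenerate} if $p,q$ are not collinear and $|p|\ne|q|$. For $n\in\Z^2_*$ we set $\mathcal P_n=\operatorname{span}_\R\{\cos n\cdot x,\sin n\cdot x\}$.
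\end{definition}

\begin{maintheorem}\label{thm1}
Let $\sigma>0$ and $a\in h^\sigma$. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mu_a$ is invariant;
\item $\mu_a$ is quasi-invariant;
\item for some $t\ne0$ and some Gaussian measure $\gamma$ on $L^2_0(\T^2)$, the measures $(\Phi_t)_*\mu_a$ and $\gamma$ are not mutually singular;
\item $\mathcal S(a)$ lies on a line through the origin or on a circle centered at the origin;
\item $\mu_a$-almost every datum is a steady state.
\end{enumerate}
\end{maintheorem}

The equivalence of (i), (iv) and (v) is Liu's theorem; (ii) and (iii) are new. The arXiv version of \cite{BL26} states the conjecture for a quantitative form of quasi-invariance. That form lies between (i) and (ii), so it is covered as well.

Theorem~\ref{thm1} follows from a result that makes no assumption on the form of the covariance.

\begin{maintheorem}\label{thm2}
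Let $0<\alpha<1$, and let $\mu$ be a Gaussian measure on $\X$ whose topological support contains $\mathcal P_p$ and $\mathcal P_q$ for some non-degenerate pair $p,q$. Then
\[
(\Phi_t)_*\mu\perp\gamma
\]
for every $t\ne0$ and every Gaussian measure $\gamma$ on $L^2_0(\T^2)$.
\end{maintheorem}

\begin{corollary}\label{cor}
For $\mu$ as in Theorem~\ref{thm2}, the measures $(\Phi_t)_*\mu$, $t\in\R$, are pairwise singular. Every quasi-invariant $\sigma$-finite measure on $\X$ is singular with respect to $\mu$.
\end{corollary}

\begin{example}
Theorem~\ref{thm2} applies to $a_n=|n|^{-r}$ with $r>1$, to $a_n=e^{-|n|}$, and to lacunary spectra containing a non-degenerate pair. It also applies to every Gaussian measure with full support in $\X$, whatever its mean and covariance. By Corollary~\ref{cor}, no such measure can be made invariant by inserting a density or a cutoff.
\end{example}

For $a\in h^0=\ell^2$ the data may be unbounded, and no uniqueness theorem is available. By a \emph{random weak solution} we mean a random element $\Omega$ of $C(\R;L^2_0(\T^2))$ that almost surely solves \eqref{euler} in the sense of distributions. It need not be a function of $\Omega(0)$.

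\begin{maintheorem}\label{thm3}
Let $a\in\ell^2$, and suppose that $\mathcal S(a)$ lies neither on a line through the origin nor on a circle centered at the origin. If $\Omega$ is a random weak solution and $\Omega(0)$ has law $\mu_a$, then the law of $\Omega(t)$ is singular with respect to $\mu_a$ for all but countably many $t$.
\end{maintheorem}

In the two excluded cases the data are steady weak solutions. So the classification holds for every $\sigma\ge0$.

\begin{remark}
In \cite{BL26} it is suggested that the conjecture might extend to $\sigma>-1$, should a suitable well-posedness theory be found. We prove nothing for $\sigma<0$. We also do not remove the countable exceptional set in Theorem~\ref{thm3}, or classify the correlated Gaussian measures that fail the support condition of Theorem~\ref{thm2}.
\end{remark}

\subsection{Ingredients of the proof}
The proof in \cite{Liu26} differentiates the identity $(\Phi_t)_*\mu_a=\mu_a$ in time. Non-singularity at a single time gives no such identity. We use three other ingredients.

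\begin{itemize}[leftmargin=2.2em]
\item[1)] \emph{An asymptotic invariant of the measure class.} Observe a sample of $\mu$ through Gaussian noise of vanishing intensity. After normalization, the posterior covariance defines a functional $\tau$ on pairs of quadratic forms on $\dot H^{-\beta}$. Suppose that $(\Phi_t)_*\mu$ is not singular with respect to a Gaussian measure. Then the particle flow map carries $\tau$ to the corresponding functional of that measure, for a set of data of positive measure (Proposition~\ref{compare}).

\item[2)] \emph{Analytic continuation in the datum.} The flow map is analytic in the datum, so this identity extends to the whole support of $\mu$. The support contains steady shear flows. Hence $\tau$ is invariant under the group that they generate.

\item[3)] \emph{Decay of negative norms.} Invariance and a monotonicity property of $\tau$ imply that small shears cannot decrease the $\dot H^{-\beta}$ norm, as measured by $\tau$ (Proposition~\ref{rigid}). But for $0<\beta<1$, shears in three evenly spread directions do decrease this norm on average at all high frequencies.
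\end{itemize}

Theorem~\ref{thm3} needs a separate argument, since no stability estimate is available. It compares the Fourier tail of the solution with a passively transported tail.

\subsection{Review of the literature}
The closest works are \cite{BL26,Liu26}. Our treatment of finite-dimensional measures adapts the closure of the Fourier support used in \cite{Liu26}, which is related to \cite{EHS17,HM06}. White noise is invariant for suitable weak solutions \cite{AC90,Fla18}, so some regularity hypothesis is necessary. Invariant measures on H\"older vorticities were constructed in \cite{Lat23}. Corollary~\ref{cor} shows that they are singular with respect to every Gaussian measure with full support.

Several singularity results are known for other equations. Oh, Sosoe and Tzvetkov \cite{OST18} disproved quasi-invariance for a dispersionless model. Coe and Tolomeo \cite{CT24} proved singularity for the Szeg\H{o} equation, in a range of regularities, outside a countable set of times. Our use of accumulating times in Theorem~\ref{thm3} is in their spirit. Nikov and Tolomeo \cite{NT26} showed that the Navier--Stokes and heat evolutions of smooth power-law Gaussian measures are mutually singular at almost every time; see also \cite{Coe26} for Schr\"odinger equations. De Suzzoni and Latocca \cite{dSL26} treated linear transport by a prescribed vector field, with covariance a power of $1-\Delta$, using the Feldman--H\'ajek theorem. That theorem does not apply here, because the transported measure is not Gaussian.

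We also use several known ideas. Analyticity in Lagrangian variables appears in \cite{Ser95,Shn12,FZ14}. The computation in 3) is a high-frequency version of the decay of negative Sobolev norms in the Kraichnan model \cite{CDG24}. The operator $\Gamma$ below is the parallel sum of \cite{AD69}, familiar from linear estimation. The functional in Section~\ref{S5} is an averaged H-measure in the sense of Tartar \cite{Tar90}.

\medskip
Section~\ref{S2} contains the Lagrangian and Gaussian preliminaries, and Section~\ref{S3} the rigidity property. Theorems~\ref{thm1} and~\ref{thm2} are proved in Section~\ref{S4}, and Theorem~\ref{thm3} in Section~\ref{S5}.

\section{Lagrangian and probabilistic setup}\label{S2}

The torus carries normalized Lebesgue measure, and $f_n$ denotes the $n$-th Fourier coefficient of $f$. Fix $\beta\in(1-\alpha,1)$, and let $\Hh=\dot H^{-\beta}$ be the real Hilbert space of zero-mean distributions with
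\[
\|f\|^2=\sum_{n\in\Z^2_*}|n|^{-2\beta}|f_n|^2 .
\]
Until the end of Section~\ref{S4}, unlabelled norms, adjoints and traces refer to $\Hh$. Borel subsets of $\X$ are Borel in $\Hh$.

\subsection{The flow map and its linearization}
Consider maps $X=\id+\xi$ of $\R^2$ with $\xi\in C^1(\T^2;\R^2)$. If $\det\nabla X>0$, then $X$ is a bi-Lipschitz diffeomorphism of $\R^2$ and induces a diffeomorphism of $\T^2$. The maps with $\det\nabla X=1$ form a topological group $\G$ for the $C^1$ topology. For $X\in\G$ put
\[
T_Xf=f\circ X^{-1},\qquad Q_X=T_X^*T_X,\qquad\text{so that}\quad Q_{G\circ X}=T_X^*Q_GT_X .
\]

Let $X_t[\Omega]\in\G$ be the particle flow of the solution with datum $\Omega\in\X$. Then $\Phi_t\Omega=T_{X_t[\Omega]}\Omega$ and $X_{-t}[\Phi_t\Omega]=X_t[\Omega]^{-1}$. For bounded data and bounded times, the vorticity is bounded in $C^\alpha$, and the velocity and $X_t^{\pm1}-\id$ are bounded in $C^{1,\alpha}$ \cite{MB02}. Below, analytic means real-analytic.

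\begin{lemma}\label{analytic}
For each $t$, the map $\Omega\mapsto X_t[\Omega]-\id$ is analytic from $\X$ to $C^{1,\alpha}$. Each Fourier coefficient of $\Phi_t\Omega$ is an analytic function of $\Omega$.
\end{lemma}

\begin{proof}
Let $X=\id+\xi$ with $\xi\in C^{1,\alpha}$ and $\det\nabla X>0$. For $v\in C^{1,\alpha}(\T^2;\R^2)$, set $M=\nabla v\,\operatorname{adj}(\nabla X)$ and
\[
\mathcal A_\xi v=\Big(M_{11}+M_{22},\ M_{21}-M_{12},\ \int_{\T^2} v\det\nabla X\Big).
\]
If $v=w\circ X$, then $M=(\det\nabla X)(\nabla w)\circ X$. Thus $\mathcal A_\xi v$ encodes the divergence, the curl and the mean of $w$. By the Schauder estimates on $\T^2$, $\mathcal A_\xi$ is an isomorphism from $C^{1,\alpha}$ onto $C^\alpha_0\times C^\alpha_0\times\R^2$, where $C_0^\alpha$ consists of the zero-mean H\"older functions. It depends polynomially on $\xi$, so its inverse is analytic in $\xi$.

Transport of vorticity says that $\xi(t)=X_t[\Omega]-\id$ satisfies
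\[
\dot\xi=\mathcal A_\xi^{-1}(0,\Omega,0),\qquad\xi(0)=0.
\]
The curve $\xi$ is locally Lipschitz with values in $C^{1,\alpha}$. It is therefore a global classical solution of this analytic ODE in a Banach space, and it depends analytically on the parameter $\Omega$. The last assertion follows from $(\Phi_t\Omega)_n=\int\Omega\,e^{-in\cdot X_t[\Omega]}$.
\end{proof}

\begin{lemma}\label{QX}
For $X\in\G$, the operator $T_X$ is bounded and invertible on $\Hh$, with bounds depending only on $\beta$ and the bi-Lipschitz constant of $X$. The map $X\mapsto Q_X$ extends to an operator-norm analytic map on the $C^1$-open set $\{\det\nabla X>0\}$.
\end{lemma}

\begin{proof}
By Parseval's identity,
\[
\|g\|_{\dot H^\beta}^2=c_\beta\int_{\T^2}\int_{\R^2}\frac{|g(x+h)-g(x)|^2}{|h|^{2+2\beta}}\,dh\,dx .
\]
For $X\in\G$, a change of variables shows that $N_X(g):=\|g\circ X^{-1}\|^2_{\dot H^\beta}$ is the same integral with the extra weight
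\[
m_X(x,h)=\left(\frac{|X(x+h)-X(x)|^2}{|h|^2}\right)^{-1-\beta}.
\]
The quotient in parentheses is a quadratic polynomial in $\xi\in C^1$ with values in the Banach algebra $L^\infty(\T^2\times\R^2)$. It is bounded away from zero when $\det\nabla X>0$. On that open set, the weighted integral is thus a bounded coercive form on $\dot H^\beta$ that depends analytically on $X$.

For $X\in\G$, preservation of area shows that $f\mapsto\|T_Xf\|^2$ is the form dual to $N_X$. The dual form is obtained by inverting the associated operator, and inversion is analytic.
\end{proof}

\begin{lemma}\label{linear}
Fix $t\in\R$, a bounded set $B\subset\X$ and $\eps>0$. There is $M_\eps<\infty$ such that, whenever $Z,Z+W\in B$,
\[
\big\|\Phi_t(Z+W)-\Phi_tZ-T_{X_t[Z]}W\big\|\le\eps\|W\|+M_\eps\|W\|_{\dot H^{-1}} .
\]
\end{lemma}

\begin{proof}
For $t'$ between $0$ and $t$, let $g=\Phi_{t'}(Z+W)$, $\delta=g-\Phi_{t'}Z$ and $u=U[\Phi_{t'}Z]$. Then
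\begin{equation}\label{delta}
\partial_{t'}\delta+u\cdot\nabla\delta=-\dvg(gU[\delta]),\qquad\delta(0)=W.
\end{equation}
The energy estimate for the difference of two Lipschitz velocities gives $\|\delta\|_{\dot H^{-1}}\lesssim\|W\|_{\dot H^{-1}}$.

Choose $\alpha'\in(1-\beta,\alpha)$. By mollification, write $g=g_1+g_2$ with $\|g_2\|_{C^{\alpha'}}\le\eps$ and $\|\nabla g_1\|_{L^\infty}\lesssim_\eps1$. Multiplication by a $C^{\alpha'}$ function is bounded on $H^{1-\beta}$. Therefore
\[
\|\dvg(gU[\delta])\|\le\|U[\delta]\cdot\nabla g_1\|_{L^2}+\|g_2U[\delta]\|_{H^{1-\beta}}
\le M'_\eps\|W\|_{\dot H^{-1}}+M\eps\|\delta\|,
\]
with $M$ independent of $\eps$. Transport by $u$ is uniformly bounded on $\Hh$ by Lemma~\ref{QX}. Duhamel's formula for \eqref{delta} and Gronwall's inequality, with $\eps=1$, give $\|\delta\|\lesssim\|W\|$. Inserting this bound in Duhamel's formula for small $\eps$ proves the lemma.
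\end{proof}

\subsection{Gaussian measures and posterior covariances}
We refer to \cite{Bog98} for the standard facts on Gaussian measures. The support of such a measure is a closed affine subspace. If $Y$ is a centered Gaussian vector in $\Hh$ with covariance $\Sigma$, then
\begin{equation}\label{var}
\E\|Y\|^2=\tr\Sigma,\qquad\operatorname{Var}\|Y\|^2=2\tr\Sigma^2\le2\|\Sigma\|\tr\Sigma .
\end{equation}
We include the proof of the following standard zero--one law.

\begin{lemma}\label{zero}
Let $\mu$ be Gaussian on $\X$, and let $F\colon\X\to\mathbb C$ be analytic. If $\mu(F=0)>0$, then $F=0$ on $\supp\mu$.
\end{lemma}

\begin{proof}
Represent $\mu$ by an almost surely convergent series $m+\sum_j\zeta_jv_j$, with independent standard Gaussians $\zeta_j$. Fix $k$ and condition on $(\zeta_j)_{j>k}$. As a function of $\zeta_1,\dots,\zeta_k$, the analytic function $F$ vanishes either identically or on a null set. Hence $\{F=0\}$ is a tail event modulo null sets, and it has probability one. Being closed, it contains the support.
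\end{proof}

Let $C\ge0$ be of trace class, and let $Q>0$, by which we mean bounded, symmetric and coercive. Define
\[
\Gamma(C,Q)=C(I+QC)^{-1}=C-C(C+Q^{-1})^{-1}C .
\]
Formally, this is the covariance of a Gaussian vector with prior covariance $C$, given an observation with noise of covariance $Q^{-1}$. We use only the following algebraic properties.

\begin{lemma}\label{Gamma}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every bounded $K$,
\[
(I-K)C(I-K)^*+KQ^{-1}K^*\ge\Gamma(C,Q),
\]
with equality for $K=C(C+Q^{-1})^{-1}$. In particular, $0\le\Gamma(C,Q)\le C$ and $\Gamma(C,Q)\le Q^{-1}$.
\item $\Gamma(TCT^*,Q)=T\,\Gamma(C,T^*QT)\,T^*$ for bounded invertible $T$, and $\Gamma(\Gamma(C,Q_1),Q_2)=\Gamma(C,Q_1+Q_2)$.
\item $\Gamma(C,Q_1)-\Gamma(C,Q_2)=\Gamma(C,Q_2)(Q_2-Q_1)\Gamma(C,Q_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $K_0=C(C+Q^{-1})^{-1}$, the difference of the two sides in (a) is $(K-K_0)(C+Q^{-1})(K-K_0)^*$. The bounds follow by taking $K=K_0$, $0$ and $I$. Parts (b) and (c) follow by substituting $\Gamma=C(I+QC)^{-1}=(I+CQ)^{-1}C$.
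\end{proof}

\section{Rigidity properties of non-singular measures}\label{S3}

Let $t\ne0$, and let $\mu,\mu'$ be Gaussian measures on $\X$ such that $(\Phi_t)_*\mu\not\perp\mu'$. Denote their means by $m,m'$ and their covariance operators on $\Hh$ by $C,C'$. By the Lebesgue decomposition, there are Borel sets $E$ and $E'=\Phi_t(E)$ with
\begin{equation}\label{E}
\mu(E)>0,\qquad(\Phi_t)_*(\mu|_E)\sim\mu'|_{E'} .
\end{equation}
This situation is symmetric under the exchange of $(\mu,E,t)$ and $(\mu',E',-t)$.

In this section we assume that \emph{at least one of $C,C'$ has infinite rank}. For $s>0$, put
\[
\Gamma_s(Q)=\Gamma(C,Q/s),\qquad\Gamma'_s(Q)=\Gamma(C',Q/s),\qquad\kappa(s)=\tr\Gamma_s(I)+\tr\Gamma_s'(I).
\]
Thus $\kappa(s)=\sum s\lambda/(s+\lambda)$, where $\lambda$ runs over the eigenvalues of $C$ and of $C'$. Consequently
\begin{equation}\label{kappa}
\kappa(s)\to0\quad\text{and}\quad s=o(\kappa(s))\qquad\text{as }s\to0 .
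\end{equation}
By Lemma~\ref{Gamma}(a), $\Gamma_s(Q)\le\max\{1,\|Q^{-1}\|\}\Gamma_s(I)$. Hence
\begin{equation}\label{bounds}
\|\Gamma_s(Q)\|\le s\|Q^{-1}\|,\qquad\tr\Gamma_s(Q)\le\max\{1,\|Q^{-1}\|\}\,\kappa(s),
\end{equation}
and the same bounds hold for $\Gamma_s'$.

Fix an ultrafilter $\mathcal U$ on $(0,1)$ converging to $0$. For $Q>0$ and bounded symmetric $A$, define
\[
\tau_s(Q,A)=\frac{\tr(A\,\Gamma_s(Q))}{\kappa(s)},\qquad\tau(Q,A)=\lim_{s\to\mathcal U}\tau_s(Q,A).
\]
Define $\tau_s'$ and $\tau'$ in the same way from $\Gamma_s'$. For $G_1,G_2\in\G$ we abbreviate $\tau[G_1,G_2]=\tau(Q_{G_1},Q_{G_2})$, and similarly for $\tau'$.

\begin{lemma}\label{tau}
The following statements hold, and so do their analogues for $\tau'$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The functional $\tau(Q,\cdot)$ is linear, bounded and positive, and it vanishes on compact operators. Moreover, $\tau(I,I)+\tau'(I,I)=1$.
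\item The functions $\tau_s$ are locally Lipschitz in $(Q,A)$, uniformly in $s$, and $\tau$ is analytic.
\item $\tau(Q_1,Q_2-Q_1)\ge\tau(Q_2,Q_2-Q_1)$ for all $Q_1,Q_2>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $A$ has finite rank, then $\tr(A\Gamma_s(Q))=O(s)$. So (a) follows from \eqref{kappa} and \eqref{bounds}. By Lemma~\ref{Gamma}(c), for $\|D\|\|Q^{-1}\|<1$,
\[
\Gamma_s(Q+D)=\sum_{k\ge0}\Gamma_s(Q)\big(-s^{-1}D\,\Gamma_s(Q)\big)^k .
\]
The $k$-th term contributes to $\tau_s(Q+D,A)$ at most
\[
\|A\|\max\{1,\|Q^{-1}\|\}\,(\|D\|\|Q^{-1}\|)^k .
\]
This bound is independent of $s$ and holds for the associated multilinear forms too, which gives (b). Finally, with $D=Q_2-Q_1$,
\[
\tr\big(D(\Gamma_s(Q_1)-\Gamma_s(Q_2))\big)=s^{-1}\tr\big(D\,\Gamma_s(Q_2)\,D\,\Gamma_s(Q_1)\big)\ge0,
\]
because $D\Gamma_s(Q_2)D$ and $\Gamma_s(Q_1)$ are nonnegative. This gives (c).
\end{proof}

For $n\in\Z^2_*$, let $B_n$ be the Fourier multiplier on $\Hh$ with symbol
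\begin{equation}\label{Bn}
b_n(k)=\frac{(n^\perp\cdot k)^2}{|n|^4}\,|k|^{2\beta}\Big(|k+n|^{-2\beta}+|k-n|^{-2\beta}-2|k|^{-2\beta}\Big),
\end{equation}
where $b_n(\pm n)=0$. The aim of this section is the following rigidity property.

\begin{proposition}\label{rigid}
Suppose that $\supp\mu$ contains $\mathcal P_p$ and $\mathcal P_q$, with $p,q$ not collinear. Then $\tau(I,I)=1/2$, and
\[
\tau(I,B_n)\ge0\qquad\text{for all }n=jp+lq,\quad j\ge1,\ l\in\Z\setminus\{0\}.
\]
\end{proposition}

\subsection{Transport of the posterior covariance}

\begin{proposition}\label{compare}
For $\mu$-almost every $\Omega\in E$ and all $G_1,G_2\in\G$,
\begin{equation}\label{identity}
\tau\big[G_1\circ X_t[\Omega],\,G_2\circ X_t[\Omega]\big]=\tau'[G_1,G_2].
\end{equation}
\end{proposition}

\begin{proof}
We first prove the inequality $\le$ at every $\Omega\in\supp(\mu|_E)$. Put $Q=Q_{G_1}$ and $A=Q_{G_2}$. Fix $\eta>0$ and an open ball $B\subset\X$ centered at $\Omega$. Note that $\mu(E\cap B)>0$. In Steps 1--3, all asymptotic statements refer to $s\to0$ with these objects fixed, and $\kappa=\kappa(s)$.

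\smallskip
\noindent\emph{Step 1: Two nearby samples.}
Let $\Sigma=\Gamma_s(\eta I)$, so that $0\le\Sigma\le C$. Take independent Gaussian vectors
\[
Z\sim\mathcal N(m,C-\Sigma),\qquad W\sim\mathcal N(0,\Sigma)
\]
in $\Hh$. Both $\Omega^\pm=Z\pm W$ have law $\mu$. By \eqref{kappa} and \eqref{bounds},
\begin{equation}\label{W}
\E\|W\|^2=O(\kappa),\qquad\E\|W\|_{\dot H^{-1}}^2=o(\kappa).
\end{equation}
The second estimate holds because the $\dot H^{-1}$ norm is given by a compact operator on $\Hh$.

Let $\mathcal E_s$ be the event that both $\Omega^+$ and $\Omega^-$ lie in $E\cap B$. For any bounded Lipschitz function $\phi$ on $\Hh$,
\[
\E|\mathbf 1_{E\cap B}(\Omega^+)-\mathbf 1_{E\cap B}(\Omega^-)|\le2\|\mathbf 1_{E\cap B}-\phi\|_{L^1(\mu)}+2\operatorname{Lip}(\phi)\,\E\|W\| .
\]
Such functions are dense in $L^1(\mu)$, and $\E\|W\|\to0$. Hence
\begin{equation}\label{prob}
\Pb(\mathcal E_s)\to\mu(E\cap B)>0 .
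\end{equation}

On $\mathcal E_s$ we have $Z\in B$, by convexity. Write $T=T_{X_t[Z]}$; this operator is uniformly bounded for $Z\in B$. Apply Lemma~\ref{linear} to $W$ and to $-W$, and use \eqref{W}. On $\mathcal E_s$ this gives
\begin{equation}\label{flip}
TW=\tfrac12(\Phi_t\Omega^+-m')-\tfrac12(\Phi_t\Omega^--m')+R,\qquad\E\big[\mathbf 1_{\mathcal E_s}\|R\|^2\big]=o(\kappa).
\end{equation}

\smallskip
\noindent\emph{Step 2: Concentration.}
Set $K=C'(C'+sQ^{-1})^{-1}$ and $J=I-K$. The operators $J$ are uniformly bounded, since
\[
Q^{1/2}JQ^{-1/2}=s\big(s+Q^{1/2}C'Q^{1/2}\big)^{-1}.
\]
Lemma~\ref{Gamma}(a) gives
\begin{equation}\label{opt}
JC'J^*+sKQ^{-1}K^*=\Gamma_s'(Q).
\end{equation}
So $JC'J^*$ has norm $O(s)$ and trace $O(\kappa)$. By \eqref{var} and \eqref{kappa}, as a function of $f$,
\begin{equation}\label{conc1}
\|A^{1/2}J(f-m')\|^2=\tr(AJC'J^*)+o(\kappa)\quad\text{in $\mu'$-probability}.
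\end{equation}
By the absolute continuity in \eqref{E}, this also holds in probability on $\mathcal E_s$ for $f=\Phi_t\Omega^\pm$.

Conditionally on $Z\in B$, the vector $A^{1/2}JTW$ is centered Gaussian. Its covariance has norm $O(s)$ and trace $O(\kappa)$, uniformly in $Z$. Therefore
\begin{equation}\label{conc2}
\|A^{1/2}JTW\|^2=\tr(AJT\Sigma T^*J^*)+o(\kappa)\quad\text{in probability on }\{Z\in B\}.
\end{equation}

\smallskip
\noindent\emph{Step 3: Comparison.}
Apply $A^{1/2}J$ to \eqref{flip}, and use the triangle inequality together with \eqref{conc1} and \eqref{conc2}. By \eqref{prob}, for all small $s$ there is a sample value $Z_s\in B$ such that $T=T_{X_t[Z_s]}$ satisfies
\[
\tr(AJT\Sigma T^*J^*)\le\tr(AJC'J^*)+o(\kappa).
\]
Add $s\tr(AKQ^{-1}K^*)$ to both sides; this is finite because $K$ is of trace class. By \eqref{opt}, the right side becomes $\tr(A\Gamma_s'(Q))+o(\kappa)$. For the left side, Lemma~\ref{Gamma}(a),(b) gives
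\[
JT\Sigma T^*J^*+sKQ^{-1}K^*\ge\Gamma(T\Sigma T^*,Q/s)=T\,\Gamma_s(T^*QT+\eta I)\,T^* .
\]
With $X^s=X_t[Z_s]$, we conclude that
\[
\tau_s\big(Q_{G_1\circ X^s}+\eta I,\ Q_{G_2\circ X^s}\big)\le\tau_s'(Q_{G_1},Q_{G_2})+o(1).
\]
As $B$ shrinks to $\Omega$, the operators $Q_{G_i\circ X^s}$ approach $Q_{G_i\circ X_t[\Omega]}$ uniformly in $s$, by Lemmas~\ref{analytic} and~\ref{QX}. Take the limit along $\mathcal U$, then shrink $B$ and let $\eta\to0$, using Lemma~\ref{tau}(b). This proves the inequality $\le$ in \eqref{identity}.

\smallskip
\noindent\emph{Step 4: Time reversal.}
For almost every $\Omega\in E$, we have both $\Omega\in\supp(\mu|_E)$ and $\Phi_t\Omega\in\supp(\mu'|_{E'})$. Apply the inequality just proved to $(\mu',E',-t)$, at the point $\Phi_t\Omega$, with the maps $G_i\circ X_t[\Omega]$. Since $X_{-t}[\Phi_t\Omega]=X_t[\Omega]^{-1}$, this is the inequality $\ge$ in \eqref{identity}.
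\end{proof}

\subsection{Invariance under the shear group}
Every $\omega\in\mathcal P_n$ is a steady state, and its flow is the shear $X_t[\omega]=\id+tU[\omega]$. Let $\mathscr S$ be the group generated by these shears for $n\in\{p,q\}$, and let $\overline{\mathscr S}$ be its closure in $\G$.

\begin{lemma}\label{group}
Under the assumptions of Proposition~\ref{rigid}, $\tau(I,I)=1/2$ and
\begin{equation}\label{inv}
\tau[G_1\circ X,G_2\circ X]=\tau[G_1,G_2]\qquad\text{for all }G_1,G_2,X\in\overline{\mathscr S}.
\end{equation}
Moreover, $\overline{\mathscr S}$ contains $\id+U[\omega]$ whenever $\omega\in\mathcal P_{jp+lq}$, $j\ge1$, $l\ne0$.
\end{lemma}

\begin{proof}
Composition on the left with a shear has the form
\[
X\mapsto X+n^\perp(c_1\cos n\cdot X+c_2\sin n\cdot X),
\]
which is analytic in $X-\id\in C^1$. Hence, for $G_1,G_2\in\mathscr S$, the left side of \eqref{identity} is analytic in $\Omega\in\X$, by Lemmas~\ref{analytic}, \ref{QX} and~\ref{tau}(b). By Lemma~\ref{zero}, \eqref{identity} then holds on all of $\supp\mu$.

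Taking $\Omega=0$ gives $\tau[G_1,G_2]=\tau'[G_1,G_2]$. In particular $\tau(I,I)=1/2$. Taking $\Omega\in\mathcal P_p\cup\mathcal P_q$ gives \eqref{inv} when $X$ is any generator of $\mathscr S$; here we use $t\ne0$. Induction on the word length and continuity give \eqref{inv} in general.

Next, the smooth divergence-free fields whose flows lie in $\overline{\mathscr S}$ form a Lie algebra. This is the usual product formula argument \cite{CHMM78}, which we recall. Let $v,w$ be two such fields. Let $c(\eps)\in\overline{\mathscr S}$ be either the product of their flows at time $\eps$, or the commutator of their flows at time $\sqrt\eps$. Then $c(\eps)=\id+\eps z+O(\eps^{3/2})$ in $C^2$, where $z=v+w$ or $z=\pm[v,w]$, respectively. This is a consistent one-step scheme for the flow of $z$ and its variational equation. So $c(\lambda/k)^k$ converges in $C^1$ to the time-$\lambda$ flow of $z$ as $k\to\infty$, for every $\lambda>0$. Negative times follow by inversion.

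For stream functions, the bracket is the Poisson bracket, and
\[
\nabla^\perp e_n\cdot\nabla e_{n'}=-(n^\perp\cdot n')e_{n+n'}.
\]
Thus, if the Lie algebra contains $U[\mathcal P_n]$ and $U[\mathcal P_{n'}]$ with $n,n'$ not collinear, it contains $U[\mathcal P_{n\pm n'}]$. Starting from $p$ and adding $\pm q$ repeatedly, we reach every $p+lq$. For $l\ne0$, adding $p$ repeatedly then reaches every $jp+lq$ with $j\ge1$.
\end{proof}

\subsection{Proof of the rigidity property}

\begin{proof}[Proof of Proposition~\ref{rigid}]
Let $n=jp+lq$ with $j\ge1$ and $l\ne0$. Let $v=|n|^{-2}\omega\,n^\perp$, where $\omega$ is $\cos n\cdot x$ or $\sin n\cdot x$. By Lemma~\ref{group}, the one-parameter group $G_\lambda=\id+\lambda v$ lies in $\overline{\mathscr S}$. Write $Q(\lambda)=Q_{G_\lambda}$, so that $Q(0)=I$. By Lemma~\ref{tau}(c),
\[
\tau[G_0,G_\lambda]-\tau[G_0,G_0]\ge\tau[G_\lambda,G_\lambda]-\tau[G_\lambda,G_0].
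\]
By \eqref{inv}, the right side equals $\tau[G_0,G_0]-\tau[G_0,G_{-\lambda}]$. Hence
\[
\tau\big(I,\,Q(\lambda)+Q(-\lambda)-2I\big)\ge0 .
\]
Since $Q(\lambda)$ is analytic in operator norm, it follows that $\tau(I,Q''(0))\ge0$.

It remains to identify $Q''(0)$. For smooth $f$ we have $T_{G_\lambda}f=e^{-\lambda v\cdot\nabla}f$, so
\[
\langle Q''(0)f,f\rangle=2\|v\cdot\nabla f\|^2+2\langle(v\cdot\nabla)^2f,f\rangle .
\]
The derivative $\partial_n=|n|^{-2}n^\perp\cdot\nabla$ commutes with multiplication by $\omega$. Summing over the two choices of $\omega$ therefore gives
\[
\|e_n\partial_nf\|^2+\|e_{-n}\partial_nf\|^2-2\|\partial_nf\|^2=\langle B_nf,f\rangle .
\]
Thus $B_n$ is the sum of the two operators $Q''(0)$, and $\tau(I,B_n)\ge0$.
\end{proof}

\section{Classification of quasi-invariant Gaussian measures}\label{S4}

\subsection{Proof of Theorem \ref{thm2}}
Suppose that $(\Phi_t)_*\mu\not\perp\gamma$. Then $\gamma(\X)>0$, so $\gamma(\X)=1$ by the zero--one law for measurable linear subspaces \cite{Bog98}. Since Fej\'er means converge in $\X$, the measure $\mu'=\gamma$ is Gaussian on $\X$. Thus \eqref{E} holds. We distinguish two cases.

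\smallskip
\noindent\emph{Case 1: One of $C,C'$ has infinite rank.}
Let $\vartheta$ be the angle between $k$ and $n$. Taylor expansion of \eqref{Bn} gives, as $|k|\to\infty$,
\begin{align*}
b_n(k)&=\sin^2\vartheta\,\big(4\beta(\beta+1)\cos^2\vartheta-2\beta\big)+o(1)\\
&=-\frac{\beta(1-\beta)}2+\beta\cos2\vartheta-\frac{\beta(\beta+1)}2\cos4\vartheta+o(1).
\end{align*}
Both cosine terms cancel when we sum over $\vartheta$, $\vartheta+\pi/3$ and $\vartheta+2\pi/3$.

The lines spanned by the vectors $jp+lq$, with $j\ge1$ and $l\ne0$, are dense among all lines through the origin. We can therefore choose three such vectors $n^1,n^2,n^3$ for which
\[
b_{n^1}(k)+b_{n^2}(k)+b_{n^3}(k)\le-\beta(1-\beta)
\]
for all but finitely many $k$. By Proposition~\ref{rigid} and Lemma~\ref{tau}(a),
\[
0\le\tau(I,B_{n^1}+B_{n^2}+B_{n^3})\le-\tfrac12\beta(1-\beta)<0,
\]
which is absurd.

\smallskip
\noindent\emph{Case 2: Both $V=\supp\mu$ and $V'=\supp\mu'$ are finite-dimensional.}
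Let $\Pi_N$ be the projection onto the modes $|n|\le N$. Let $\ell$ be an affine function of these modes that vanishes on $V'$. Then $\ell\circ\Phi_t$ vanishes almost everywhere on $E$, and hence on $V$ by Lemmas~\ref{analytic} and~\ref{zero}. Thus $\Pi_N\Phi_t(V)\subset\Pi_NV'$ for all $N$. Since $\Pi_N$ is injective on $V'$ for large $N$, we obtain $\Phi_t(V)\subset V'$. In the same way, $\Phi_{-t}(V')\subset V$.

Both affine spaces contain $0$, so they are linear. The scaling identity $\Phi_{\lambda t}\Omega=\lambda^{-1}\Phi_t(\lambda\Omega)$ now shows that $\Phi_{t'}(V)\subset V'$ and $\Phi_{t'}(V')\subset V$ for all $t'\ne0$. Letting $t'\to0$ gives $V=V'$, and this space is preserved by the flow.

Differentiating in time, we find that $U[\omega]\cdot\nabla\omega\in V$ for every trigonometric polynomial $\omega\in V$. By polarization, if $e_n$ and $e_{n'}$ belong to the complexification of $V$, then so does
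\[
U[e_n]\cdot\nabla e_{n'}+U[e_{n'}]\cdot\nabla e_n=(n^\perp\cdot n')\big(|n|^{-2}-|n'|^{-2}\big)e_{n+n'} .
\]
We may assume that $|p|>|q|$ and $p\cdot q\ge0$. Then $(p+lq,q)$ is non-degenerate for every $l\ge0$. By induction, $V$ contains all the planes $\mathcal P_{p+lq}$, $l\ge0$. This contradicts $\dim V<\infty$. \qed

\subsection{Proof of Theorem \ref{thm1}}
The implications (v)$\Rightarrow$(i)$\Rightarrow$(ii)$\Rightarrow$(iii) are immediate.

\smallskip
\noindent(iii)$\Rightarrow$(iv). Choose $\alpha<\min\{\sigma,1\}$. For $n\in\mathcal S(a)$, the plane $\mathcal P_n$ lies in the Cameron--Martin space of $\mu_a$, and hence in its support. By Theorem~\ref{thm2}, $\mathcal S(a)$ contains no non-degenerate pair. Suppose that it contains two non-collinear vectors. They must have equal length. Every other element is non-collinear with one of them, so it has that length too.

\smallskip
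\noindent(iv)$\Rightarrow$(v). If $\mathcal S(a)\subset\R n$, then $\Omega$ is constant in the direction $n^\perp$, and $U[\Omega]$ is parallel to $n^\perp$. If $\mathcal S(a)$ lies on the circle of radius $R$, then $U[\Omega]=-R^{-2}\nabla^\perp\Omega$. In both cases $U[\Omega]\cdot\nabla\Omega=0$. \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
Put $\mu_t=(\Phi_t)_*\mu$. For $t\ne t'$, applying the bijection $\Phi_{t'}$ to the relation $\mu_{t-t'}\perp\mu$ gives $\mu_t\perp\mu_{t'}$.

Let $\nu$ be quasi-invariant and $\sigma$-finite. After passing to an equivalent measure, we may take it finite. If $\nu\not\perp\mu$, then for each $t$ the part $\nu_t$ of $\nu$ that is absolutely continuous with respect to $\mu_t$ is nonzero. The $\nu_t$ are pairwise singular and dominated by $\nu$. Hence $\sum_t\nu_t(\X)\le\nu(\X)$, which is impossible for uncountably many positive terms.
\end{proof}

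\section{The endpoint regularity}\label{S5}

In this section, $\|\cdot\|_r$ is the $L^r$ norm and $\langle\cdot,\cdot\rangle$ is the complex $L^2$ product. We use the periodic versions of two standard results. Let $u\in L^\infty_{loc}(\R;H^1(\T^2))$ be divergence-free, and let $t_0\in\R$.

\begin{itemize}[leftmargin=2.8em]
\item[(F1)] (DiPerna--Lions \cite{DL89}.) The field $u$ has a flow $X_t$ of almost everywhere invertible, measure-preserving maps, with $X_{t_0}=\id$. For $w_0\in L^2$, the function $w_0\circ X_t^{-1}$ is the unique solution in $L^\infty_{loc}(\R;L^2)$ of
\[
\partial_tw+u\cdot\nabla w=0,\qquad w(t_0)=w_0.
\]
For $2\le r<\infty$, this solution depends continuously in $C_{loc}(\R;L^r)$ on $(u,w_0)\in L^1_{loc}(\R;H^1)\times L^r$.
\item[(F2)] (Crippa--De Lellis \cite{CDL08}.) For every $t$ and $\eps>0$, the maps $X_t$ and $X_t^{-1}$ are Lipschitz outside sets of measure at most $\eps$.
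\end{itemize}

If $a\in h^\sigma$ for some $\sigma>0$, then (F1) shows that any random weak solution with initial law $\mu_a$ has bounded vorticity. By Yudovich's uniqueness theorem \cite{MB02}, it equals $\Phi_t\Omega(0)$, and Theorem~\ref{thm3} follows from Theorem~\ref{thm1}. From now on we assume that
\begin{equation}\label{rough}
a\in\ell^2,\qquad a\notin h^\sigma\quad\text{for every }\sigma>0 .
\end{equation}

\subsection{Separation of scales and commutators}

\begin{lemma}\label{scales}
Under \eqref{rough}, there are numbers $N_j\ge j$ such that $d_j^2:=2\sum_{|n|>jN_j}a_n^2>0$ and
\[
\sum_{|n|\le jN_j}a_n^2\min\{1,|n|^2/N_j^2\}=o(d_j^2).
\]
\end{lemma}

\begin{proof}
Let $\Theta(N)=\sum a_n^2\min\{1,|n|^2/N^2\}$, and fix $j\ge2$. If $\Theta(j^3N)\le(1-1/j)\Theta(N)$ for all large $N$, then $\Theta$ decays like a power of $N$, contrary to \eqref{rough}. So there is $N_j\ge j$ with
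\[
\Theta(j^2N_j)\ge(1-1/j)\,\Theta(N_j/j).
\]
Put $\theta_j=\sum_{|n|\le jN_j}a_n^2\min\{1,j^2|n|^2/N_j^2\}$. Then
\[
\Theta(N_j/j)=\theta_j+\tfrac12d_j^2,\qquad\Theta(j^2N_j)\le j^{-2}\theta_j+\tfrac12d_j^2 .
\]
Hence $(1-j^{-1}-j^{-2})\theta_j\le d_j^2/(2j)$, which gives the estimate. Finally, $d_j>0$ because $\mathcal S(a)$ is infinite.
\end{proof}

Write $f/d_j=\ell_j(f)+h_j(f)$, where $h_j$ contains the modes $|n|>jN_j$ and $\ell_j$ the others. Under $\mu_a$, the value of $h_j$ at each point is a standard Gaussian, so $\int\|h_j\|_4^4\,d\mu_a=3$. Fix a free ultrafilter on the indices $j$, and for a bounded operator $R$ on $L^2$ set
\begin{equation}\label{varrho}
\varrho(R)=\lim_j\int\langle Rh_j,h_j\rangle\,d\mu_a=\lim_j\frac2{d_j^2}\sum_{|n|>jN_j}a_n^2\langle Re_n,e_n\rangle .
\end{equation}
Then $\varrho(I)=1$, and $\varrho$ vanishes on multipliers whose symbols tend to zero at infinity.

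Let $S$ be the Beurling transform, that is, the multiplier with symbol
\[
z_n=\frac{n_1-in_2}{n_1+in_2},\qquad z_0=0.
\]
Let $P_0$ be the projection onto zero-mean functions. Let $\mathscr A$ be the algebra generated by $S$, $P_0$ and the multiplications by $e_n$, $n\in\Z^2$. Its elements and their adjoints are bounded on $L^4$. Write $L_\omega=U[\omega]\cdot\nabla$.

\begin{lemma}\label{comm}
Let $R\in\mathscr A$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\omega$ is a real zero-mean trigonometric polynomial, then $[L_\omega,R]\in\mathscr A$. The form $\langle[L_\omega,R]w,w\rangle$ extends continuously to $(\omega,w)\in L^2_0\times L^4$, with
\[
|\langle[L_\omega,R]w,w\rangle|\le M_R\|\omega\|_2\|w\|_4^2 .
\]
\item If $\omega\in C(\R;L^2_0)$ and $w$ solves $\partial_tw+L_{\omega(t)}w=0$ with data in $L^4$, then
\[
\frac d{dt}\langle Rw,w\rangle=\langle[L_{\omega(t)},R]w,w\rangle .
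\]
\item For $p\in\Z^2_*$ and $k\in\{1,2\}$, the operator $[L_{e_p},e_{-p}S^k]$ is a multiplier with symbol
\[
\frac{ik}{2z_p}\,z_n^{k-1}(z_n-z_p)^2+O(|n|^{-1}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u=U[\omega]$ and $v=u_1+iu_2$. In terms of the Wirtinger derivatives, $L_\omega=v\partial+\bar v\bar\partial$ and $S\bar\partial=\partial$. Expanding the identity $\partial L_\omega f=S\bar\partial L_\omega f$ gives
\[
[L_\omega,S]=\big(S(\bar\partial v)S+S(\bar\partial\bar v)-(\partial v)S-(\partial\bar v)\big)P_0 .
\]
Also $[L_\omega,P_0]=0$ and $[L_\omega,e_n]=i(n\cdot u)e_n$. By the Leibniz rule, $[L_\omega,R]$ is a finite sum of operators $R_1bR_2$. Here $R_1,R_2\in\mathscr A$ do not depend on $\omega$, and $b$ is a component of $u$ or of $\nabla u$. H\"older's inequality gives (a).

For smooth $\omega$ and $w$, part (b) follows from the skew-symmetry of $L_\omega$. Its integrated form passes to the limit by (a) and (F1).

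For (c), note that $L_{e_p}e_n=|p|^{-2}(p^\perp\cdot n)e_{n+p}$. The symbol is therefore
\[
|p|^{-2}(p^\perp\cdot n)(z_n^k-z_{n+p}^k)=-2ik\,z_n^k\sin^2\vartheta+O(|n|^{-1}),
\]
where $\vartheta$ is the angle between $n$ and $p$. It remains to use $\sin^2\vartheta=-(z_n-z_p)^2/(4z_nz_p)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Assume \eqref{rough}, and suppose that the law of $\Omega(t)$ fails to be singular with respect to $\mu_a$ for uncountably many $t$.

\smallskip
\noindent\emph{Step 1: Choice of times.}
For each such $t$ there is an event $E_t\in\sigma(\Omega(t))$ of positive probability on which the law of $\Omega(t)$ has a bounded density with respect to $\mu_a$. The points $(t,\mathbf 1_{E_t})$ form an uncountable subset of the separable space $\R\times L^1(\sigma(\Omega),\Pb)$, so one of them is not isolated. We may thus choose $t_0$ and $t_i\to t_0$, with $t_i\ne t_0$ for $i\ge1$, such that
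\[
\sum_{i\ge1}\Pb(E_{t_0}\setminus E_{t_i})<\Pb(E_{t_0}).
\]
Then $E_*=\bigcap_{i\ge0}E_{t_i}$ has positive probability.

Let $F\subset E_*$ be an event. Let $\phi_j$ be a sequence bounded in $L^2(\mu_a)$, with $\phi_j$ depending only on the modes $|n|>jN_j$. For each $i\ge0$,
\begin{equation}\label{mix}
\E[\mathbf 1_F\,\phi_j(\Omega(t_i))]=\Pb(F)\int\phi_j\,d\mu_a+o(1)\qquad\text{as }j\to\infty .
\end{equation}
Indeed, the law of $\Omega(t_i)$ on $F$ has a bounded density. This density can be approximated in $L^2(\mu_a)$ by functions of finitely many modes, and these are independent of $\phi_j$ for large $j$.

\smallskip
\noindent\emph{Step 2: The tail is passively transported.}
Let $X_t$ be the flow of $U[\Omega]$ with $X_{t_0}=\id$, and put $w_j(t)=h_j(\Omega(t_0))\circ X_t^{-1}$. This is a random variable by the continuity in (F1). We claim that, along a subsequence of the indices $j$ and for every $i$,
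\begin{equation}\label{tail}
\E\big[\mathbf 1_{E_*}\|\delta_j\|_2^2\big]\to0,\qquad\text{where }\delta_j=w_j(t_i)-h_j(\Omega(t_i)).
\end{equation}
The ultrafilter in \eqref{varrho} is taken on this subsequence.

Define
\[
\osc_r(f)=r^{-2}\iint_{\operatorname{dist}(x,y)\le r}\min\{1,|f(x)-f(y)|\}\,dx\,dy .
\]
By Lemma~\ref{scales}, $\int\osc_{\Lambda/N_j}(\ell_j)\,d\mu_a\to0$ for each $\Lambda$. Pass to a subsequence along which, almost surely on $E_*$,
\[
\osc_{\Lambda/N_j}\big(\ell_j(\Omega(t_i))\big)\to0\qquad\text{for all integers }\Lambda\ge1,\ i\ge0.
\]
If $Y$ preserves measure and is $\Lambda$-Lipschitz outside a set of measure $\eps$, a change of variables gives
\[
\osc_r(f\circ Y)\lesssim\eps+\Lambda^2\osc_{\Lambda r}(f).
\]

Fix $i$ and write $X=X_{t_i}$. Since $\Omega(t_i)=\Omega(t_0)\circ X^{-1}$ by (F1), we have
\[
\delta_j=\ell_j(\Omega(t_i))-\ell_j(\Omega(t_0))\circ X^{-1}.
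\]
By (F2), both $\osc_{1/N_j}(\delta_j)$ and $\osc_{1/N_j}(\delta_j\circ X)$ therefore tend to zero almost surely on $E_*$.

Let $\mathcal M_j$ denote averaging over discs of radius $1/N_j$. Splitting the increments of $f$ according to whether they exceed $1$, we get
\[
\|f-\mathcal M_jf\|_2^2\lesssim\osc_{1/N_j}(f)+\osc_{1/N_j}(f)^{1/2}\|f\|_4^2 .
\]
On functions with frequencies $|n|>jN_j$, the $L^2$ operator norm of the symmetric operator $\mathcal M_j$ tends to zero. Now use these two facts in the identity
\[
\|\delta_j\|_2^2=\langle\delta_j\circ X,h_j(\Omega(t_0))\rangle-\langle\delta_j,h_j(\Omega(t_i))\rangle .
\]
We obtain
\[
\|\delta_j\|_2^2\le\eps_j\big(1+\|h_j(\Omega(t_0))\|_4^2+\|h_j(\Omega(t_i))\|_4^2\big),
\]
where $\eps_j\to0$ almost surely on $E_*$. The factor in parentheses is bounded in $L^2(E_*)$, and it dominates $\|\delta_j\|_2^2$ up to a constant. Uniform integrability gives \eqref{tail}.

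Combining \eqref{varrho}, \eqref{mix} and \eqref{tail}, we have, for $R\in\mathscr A$, $F\subset E_*$ and $i\ge0$,
\begin{equation}\label{const}
\lim_j\E\big[\mathbf 1_F\langle Rw_j(t_i),w_j(t_i)\rangle\big]=\Pb(F)\,\varrho(R).
\end{equation}

\smallskip
\noindent\emph{Step 3: Differentiation at $t_0$.}
Let $p\in\mathcal S(a)$, $k\in\{1,2\}$ and $R=e_{-p}S^k$. Almost surely on $E_*$, the $p$-th coefficient of $\Omega(t_0)$ is nonzero. So we can fix a point $\omega^0$ in the support of the law of $\Omega(t_0)$ on $E_*$ with $\omega^0_p\ne0$.

Given $\eps\in(0,1)$, take a real zero-mean trigonometric polynomial $\omega$ with $\|\omega-\omega^0\|_2\le\eps/3$. By continuity of the paths, for small $r>0$ the event
\[
F=E_*\cap\Big\{\sup_{|t-t_0|\le r}\|\Omega(t)-\omega\|_2\le\eps\Big\}
\]
has positive probability. Write $\mathcal J_R(t)=\langle Rw_j(t),w_j(t)\rangle$ and $R_*=[L_\omega,R]\in\mathscr A$. Apply Lemma~\ref{comm}(a),(b) first to $R$ and then to $R_*$, and recall that $\|w_j(t)\|_4$ is constant in time. On $F$, for $0<|t_i-t_0|\le r$, this gives
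\[
\left|\frac{\mathcal J_R(t_i)-\mathcal J_R(t_0)}{t_i-t_0}-\mathcal J_{R_*}(t_0)\right|
\le\big(M_R\,\eps+M_{R_*}(\|\omega\|_2+1)|t_i-t_0|\big)\|w_j(t_0)\|_4^2 .
\]
Take expectations on $F$ and the limit in $j$. By \eqref{const}, the difference quotient contributes zero. By \eqref{mix}, the factor $\|w_j(t_0)\|_4^2$ contributes at most $\sqrt3\,\Pb(F)$. Dividing by $\Pb(F)$ and letting $i\to\infty$, we find
\[
|\varrho(R_*)|\le\sqrt3\,M_R\,\eps .
\]
The operator $[L_{e_n},R]$ shifts frequencies by $n-p$. Hence \eqref{varrho} gives $\varrho(R_*)=\omega_p\,\varrho([L_{e_p},R])$. As $\eps\to0$ we have $\omega_p\to\omega_p^0\ne0$, so $\varrho([L_{e_p},R])=0$. By Lemma~\ref{comm}(c),
\begin{equation}\label{poly}
\varrho\big((S-z_p)^2\big)=\varrho\big(S(S-z_p)^2\big)=0\qquad\text{for all }p\in\mathcal S(a).
\end{equation}

\smallskip
\noindent\emph{Step 4: Conclusion.}
Choose non-collinear $p,q\in\mathcal S(a)$, so that $z_p\ne z_q$. By B\'ezout's identity, there are polynomials $f,g$ of degree at most one with
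\[
f(z)(z-z_p)^2+g(z)(z-z_q)^2=1 .
\]
Substituting $S$ for $z$ and using \eqref{poly}, we obtain $\varrho(I)=0$. This contradicts $\varrho(I)=1$. \qed

\end{document}
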